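# The Mézard–Parisi formula for elastic manifolds without symmetry, and Flory exponents in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben Arous and Kivimae expressed the large-$N$ free energy of the elastic manifold through a unique saddle point. Their result requires a fixed transitive graph, identically distributed disorder of bounded variance, and positive temperature. We prove a single minimisation formula for an arbitrary positive definite elastic matrix and site-dependent disorder with isotropic increments, at every temperature including zero. The formula is also an upper bound for every finite $N$. At positive temperature we prove uniqueness of the minimiser, identify it with the law of replica distances, and determine the replica symmetric phase exactly. On tori we show that the large-$N$ and infinite-volume limits can be taken jointly. We deduce full replica symmetry breaking at small mass in internal dimensions 3 and 4, and the Flory roughness exponent for power-law disorder in internal dimensions 2 and 3.

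## 1. Introduction

### 1.1 The model

Let $\Omega$ be a finite set and $A$ any symmetric positive definite matrix indexed by $\Omega$. We identify vectors in $\mathbb R^\Omega$ with diagonal matrices. For each site $x$ let
$$f_x(r)=\int_{(0,\infty)}(1-e^{-\lambda r})\,\nu_x(d\lambda),\qquad 0<S_x:=f_x'(0)<\infty,$$
where $\nu_x$ is a positive measure. The function $f_x$ may be unbounded. Let $V_x$ be independent continuous centred Gaussian fields on $\mathbb R^N$ with $V_x(0)=0$ and
$$\mathbb E(V_x(a)-V_x(b))^2=2Nf_x(|a-b|^2/2N).$$
For $u\in(\mathbb R^N)^\Omega$ put
$$H^0_A(u)=\tfrac12\sum_{x,x'}A_{xx'}\,u(x)\cdot u(x'),\qquad H_A(u)=H_A^0(u)+\sum_xV_x(u(x)),$$
$$P_{N,\beta}=\frac1{\beta N}\mathbb E\log\frac{\int e^{-\beta H_A}du}{\int e^{-\beta H^0_A}du},\qquad P_{N,\infty}=-\frac1N\mathbb E\min H_A .$$
Sudakov–Fernique comparison with linear fields gives $\mathbb E\sup_u(-\sum_xV_x(u(x))-\epsilon|u|^2)<\infty$ for all $\epsilon>0$, so these quantities are finite.

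We write $\langle\cdot\rangle$ for the Gibbs average over independent replicas $u,u',\dots$. For $\beta=\infty$ it denotes evaluation at a measurably chosen minimiser, and terms with a factor $1/\beta$ are omitted. Set
$$\rho_x=|u(x)-u'(x)|^2/2N,\qquad \widehat Q_{xx'}=u(x)\cdot u(x')/N .$$

The model of [BK2] is the case where $A=\mu-t\Delta$ on a torus and $f_x(r)=B(0)-B(2r)$. The external field of [BK2] is removed by translating $u$. Subtracting $V_x(0)$ changes neither the Gibbs measure nor the expected free energy.

### 1.2 Previous results

Mézard and Parisi [MP] predicted the large-$N$ solution and its roughness exponents by the replica method. The best rigorous results I know are the following.

- Klimovsky [K] proved a saddle-point formula for one site, allowing isotropic increments.
- Ben Arous and Kivimae [BK1] proved a sup–inf formula over vector-valued paths, for bounded $f$ and $\beta<\infty$. Their formula for the spherical variant allows general elastic matrices.
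- In [BK2] they used transitivity to reduce this to a unique saddle point $(q_c,\zeta_c)$. They identified it with the squared radius and the overlap law, and characterised the replica symmetric phase and the Larkin mass.
- In [BK3] they computed wandering exponents for a continuum limit in internal dimension $d=1$, with bounded $f$ and with $N\to\infty$ first. They note that the reliance of [BK2] on translation invariance prevents a direct treatment of other boundary conditions.
- At zero temperature, Ben Arous, Bourgade and McKenna [BBM] computed the annealed complexity. Xu and Zeng [XZ] computed the ground state energy above the Larkin mass.

### 1.3 Results for arbitrary $A$

For $s\ge0$ let $\hat f_x(s)=\sup_{r\ge0}(f_x(r)-sr)$, and let $r_x(s)\in[0,\infty]$ be the maximiser. Thus $r_x=(f_x')^{-1}$ on $[0,S_x]$, $r_x=0$ beyond $S_x$, and $\hat f_x'=-r_x$.

A *path* is a right-continuous, coordinatewise nondecreasing map $\sigma:[0,\beta)\to\prod_x[0,S_x]$. Following [MP], put $[\sigma](y)=y\sigma(y)-\int_0^y\sigma$. Define
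$$\mathcal M_\beta(\sigma)=\frac12\operatorname{Tr}(A^{-1}\sigma(0))+\frac12\int_0^\beta\Big\{\frac{\log\det(I+A^{-1}[\sigma](y))}{y^2}+\sum_x\hat f_x(\sigma_x(y))\Big\}dy .$$

**Theorem 1 (free energy).** For every $\beta\in(0,\infty]$ the minimum $P_\beta=\min_\sigma\mathcal M_\beta(\sigma)$ is attained, and
$$P_{N,\beta}\le P_\beta\quad\text{for all }N\ge1,\qquad \lim_{N\to\infty}P_{N,\beta}=P_\beta .$$

**Theorem 2 (uniqueness and identification).** Let $\sigma$ be a minimiser.

(a) For $\beta\in(0,\infty]$ we have $\mathbb E\langle\|\widehat Q-Q\|\rangle\to0$, where $Q=\beta^{-1}A^{-1}+Q^\circ$ and
$$Q^\circ=A^{-1}\sigma(0)A^{-1}+\int_0^\beta\big(A^{-1}-(A+[\sigma](y))^{-1}\big)\frac{dy}{y^2}.$$

(b) For $\beta<\infty$ the minimiser is unique. For each $x$, the law of $\rho_x$ under $\mathbb E\langle\cdot\rangle$ converges to that of $r_x(\sigma_x(y))$, with $y$ uniform on $[0,\beta)$.

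In the setting of [BK2], $q_c=Q_{xx}$ and $\zeta_c$ is the law of $Q_{xx}-r_x(\sigma_x(y))$.

For $\beta<\infty$, call the model *replica symmetric* (RS) if the minimiser is constant. Equivalently, every $\rho_x$ has a deterministic limit. Put
$$\sigma_x^0=f_x'\big((A^{-1})_{xx}/\beta\big),\qquad W_\beta=\operatorname{diag}\big|f_x''\big((A^{-1})_{xx}/\beta\big)\big|,\qquad T_{xx'}=\big((A^{-1})_{xx'}\big)^2 .$$
Let $\Lambda_\beta$ be the spectral radius of $W_\beta T$. As $\beta\to\infty$ it increases to a limit $\Lambda_\infty\in(0,\infty]$.

**Theorem 3 (RS phase and Larkin criterion).** The model is RS if and only if
$$\log\det(I+\beta A^{-1}\kappa)\ \ge\ \beta^2\sum_x\big(\hat f_x(\sigma^0_x)-\hat f_x(\sigma_x^0+\kappa_x)\big)\quad\text{for all }\kappa\in[0,\infty)^\Omega. \tag{1}$$
It is not RS if $\Lambda_\beta>1$. It is RS for all $\beta<\infty$ if and only if $\Lambda_\infty\le1$.

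In the setting of [BK2], $\Lambda_\infty=4B''(0)|\Omega|^{-1}\operatorname{Tr}(\mu-t\Delta)^{-2}$, so $\Lambda_\infty=1$ is the equation for the Larkin mass.

### 1.4 Results in infinite volume

Now let $\Omega=(\mathbb Z/L\mathbb Z)^d$, $A=\mu-\Delta$ with $\mu>0$, and $f_x=f$. The elastic constant has been set to 1 by rescaling $u$. Let $dp$ be normalised Lebesgue measure on $[-\pi,\pi]^d$, and put
$$e(p)=2\sum_i(1-\cos p_i),\qquad R_j(m)=\int\frac{dp}{(m+e(p))^j},\qquad\omega(s)=\hat f''(s)=\frac1{|f''(r(s))|}.$$
Let $\mathcal K$ be the set of convex nondecreasing functions $K$ on $[0,S)$ with $K(0)=\mu$ and slopes at most $\beta$. Write $K(S)=K(S-)$ and
$$\mathcal E(K)=\frac12\int_0^S\big\{R_1(K(s))+(K(s)-\mu)\,\omega(s)\big\}ds-\frac1{2\beta}\int_\mu^{K(S)}R_1(m)\,dm .$$

**Theorem 4 (joint limit).** Let $d\ge1$ and $\beta\in(0,\infty]$. Then $\sup_LL^{-d}|P_{N,\beta}-P_\beta|\to0$ as $N\to\infty$. The functional $\mathcal E$ has a unique minimiser $K\in\mathcal K$. As $\min(N,L)\to\infty$, we have $L^{-d}P_{N,\beta}\to\mathcal E(K)$ and, for each $z\in\mathbb Z^d$,
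$$\frac{\mathbb E\langle u(0)\cdot u(z)\rangle}N\to\int\cos(p\cdot z)\Big\{\int_0^S\frac{ds}{(e(p)+K(s))^2}+\frac1{\beta(e(p)+K(S))}\Big\}dp. \tag{2}$$
If $\beta<\infty$, and $N\to\infty$ is followed by $L\to\infty$, then $f'(\rho_0)$ converges in law. The limiting distribution function on $[0,S)$ is $K'(s+)/\beta$.

Let $\mathcal D_\mu(z)$ be the joint limit of $N^{-1}\mathbb E\langle|u(z)-u(0)|^2\rangle$. For $d\le4$ define $m(s)>0$ by $R_2(m(s))=\omega(s)$ for $0<s<S$, and put
$$\mathcal D_*(z)=2\int_0^S\!\!\int\frac{1-\cos(p\cdot z)}{(e(p)+m(s))^2}\,dp\,ds .$$
Neither $m$ nor $\mathcal D_*$ depends on $\beta$ or $\mu$.

**Theorem 5 (small mass).** Let $\beta\in(0,\infty]$ and assume one of the following.

- (i) $d\in\{3,4\}$ and $f$ is arbitrary.
- (ii) $d\le3$, $f'(r)=S(1+r)^{-\gamma}$ with $\gamma>0$, and $\zeta:=\dfrac{4-d}{2(1+\gamma)}$ lies in $(1-d/2,\,1)$. For $d=2,3$ this allows every $\gamma>0$.

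Then there is $s_2>0$ such that $K=\max(\mu,m)$ on $(0,s_2)$ for all sufficiently small $\mu$. Moreover,
$$\sup_z\limsup_{\mu\downarrow0}|\mathcal D_\mu(z)-\mathcal D_*(z)|<\infty .$$
In case (ii), $\mathcal D_*(z)\sim c|z|^{2\zeta}$ as $|z|\to\infty$, with $c>0$. For $\beta<\infty$ and small $\mu$, the support of the limiting law of $\rho_0$ contains an interval $[r(s_2),r_\mu]$, where $r_\mu\to\infty$ as $\mu\downarrow0$.

The exponent $\zeta$ is the Flory exponent predicted in [MP], and the last assertion is full replica symmetry breaking. The mass is removed last. I make no claim about exponents at fixed $N$.

**Method.** The proofs do not use the results of [BK1, BK2, BK3]. They run Guerra's interpolation [G] and the Aizenman–Sims–Starr scheme [ASS], in Panchenko's form [P1, P2], on distances instead of overlaps. This removes the supremum over radii. The quadratic counterterm in Section 3 is akin to the self-overlap correction in [C]. Identification by differentiating the free energy goes back to Talagrand and Panchenko; our dilation perturbation replaces the $p$-spin decomposition of [BK2, §5]. Theorem 3 rests on a Hardy-type inequality, Lemma 8, which takes the place of convexity.

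## 2. Preliminaries

Let $s$ be bounded, nondecreasing and right-continuous. For $\beta<\infty$ write $\bar s=\beta^{-1}\int_0^\beta s$. Differentiation in $\beta$ gives
$$\int_0^\beta[s]\frac{dy}{y^2}=\bar s-s(0),\qquad\int_0^\beta[s]^2\frac{dy}{y^2}=\int_0^\beta(s-\bar s)^2dy. \tag{3}$$

Write $\mathcal M_\beta=\Psi+\frac12\sum_x\int\hat f_x(\sigma_x)$. For $\kappa\ge0$ let
$$J(\kappa)=\operatorname{Tr}(A^{-1}\kappa)-\log\det(I+A^{-1}\kappa).$$
Then $0\le J(\kappa)\le\frac12\kappa^{\mathsf T}T\kappa$, and the upper bound is the second-order Taylor term of $J$ at 0. By (3),
$$\Psi(\sigma)=\tfrac12\operatorname{Tr}(A^{-1}\bar\sigma)-\tfrac12\int_0^\beta J([\sigma](y))\frac{dy}{y^2}. \tag{4}$$
Since $[\sigma](y)\le yS$, the integrand is bounded. So $\Psi$ is continuous under a.e. convergence of paths. By Fatou's lemma $\mathcal M_\beta$ is lower semicontinuous, and hence so is $\mathcal M_\infty=\sup_\beta\mathcal M_\beta$. Helly's theorem now gives the existence of minimisers.

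We have $0\preceq A^{-1}-(A+\kappa)^{-1}\preceq A^{-1}\kappa A^{-1}$. Thus, for any fixed path of finite cost and any $\beta\le\infty$, (3) gives
$$\nabla_A\mathcal M_\beta(\sigma)=-\tfrac12Q^\circ,\qquad0\preceq Q^\circ\preceq A^{-1}SA^{-1}. \tag{5}$$

The substitution $(A,f,\sigma)\mapsto(\beta A,\beta^2f,\beta^2\sigma(\beta\,\cdot))$ reduces finite $\beta$ to $\beta=1$. It multiplies both $P_{N,\beta}$ and $\mathcal M_\beta$ by $\beta$. When $\beta=1$ we drop the subscript and write $\mathbb G_N$ for the Gaussian probability measure proportional to $e^{-H_A^0}du$.

We use two standard facts.

**(G)** For a centred Gaussian field $U$ put $d_U(u,u')=\mathbb E(U(u)-U(u'))^2$. If the covariance depends smoothly on a parameter, Gaussian integration by parts gives
$$\partial\,\mathbb E\log\int e^Ud\pi=\tfrac14\mathbb E\langle\partial d_U(u,u')\rangle.$$
We apply this only to finite measures $\pi$ and to covariances bounded on the support of $\pi$. By exhaustion with balls, it shows that $P_N$ is monotone in the $f_x$.

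**(T)** Suppose that $\phi_N$ are convex near 0, $\limsup_N\phi_N\le\phi$ pointwise, $\phi_N(0)\to\phi(0)$, and $\phi$ is differentiable at 0. Then any subgradients of $\phi_N$ at 0 converge to $\phi'(0)$. This follows by comparing difference quotients.

## 3. The upper bound for every $N$

Let $\beta=1$. A *step path* takes the value $\sigma_j$ on $[v_j,v_{j+1})$, where $0=v_0<\dots<v_{k+1}=1$. Let $(w_\alpha)_{\alpha\in\mathbb N^k}$ be the Ruelle cascade with parameters $v_1,\dots,v_k$. Let $\alpha\wedge\alpha'$ be the length of the common prefix of two leaves.

Attach independent marks to the vertices of the tree, identically distributed within each generation. Let $X_\alpha$ be a fixed function $X_k$ of the marks from the root to $\alpha$, with $\mathbb Ee^{|X_k|}<\infty$. We use the following facts [PT, §3].

**(C1)** Define $X_{j-1}=v_j^{-1}\log\mathbb E_je^{v_jX_j}$, where $\mathbb E_j$ integrates the mark of generation $j$. Then $\mathbb E\log\sum_\alpha w_\alpha e^{X_\alpha}=\mathbb EX_0$.

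**(C2)** Sample $\alpha,\alpha'$ independently with weights proportional to $w_\alpha e^{X_\alpha}$. Under the averaged law, $\alpha\wedge\alpha'$ equals $j$ with probability $v_{j+1}-v_j$, and it is independent of the marks along $\alpha$.

Let $z_x(\alpha)\in\mathbb R^N$ have independent centred Gaussian coordinates with covariance $(\sigma_{\alpha\wedge\alpha'})_x$, independently over $x$. These fields are sums of independent marks along the tree. Let $\pi$ be a nonzero finite measure of compact support, and $U$ an independent continuous centred Gaussian field. Set
$$\psi(\pi,U,\sigma)=\mathbb E\log\sum_\alpha w_\alpha\int\exp\Big(U(u)+\sum_x\big\{z_x(\alpha)\cdot u(x)-\tfrac12(\sigma_k-\bar\sigma)_x|u(x)|^2\big\}\Big)\pi(du).$$
By (C1), refining the partition does not change this value.

**Lemma 6.** (a) For step paths $\sigma$ and $\sigma'$,
$$\frac d{dt}\psi\big(\pi,\sqrt t\,U,(1-t)\sigma+t\sigma'\big)=\tfrac14\mathbb E\big\langle d_U(u,u')+2N(\sigma'-\sigma)_{\alpha\wedge\alpha'}\cdot\rho\big\rangle_t .$$
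In particular, $\psi(\pi,0,\sigma)$ is nondecreasing in $\sigma$.

(b) Let $\pi_R$ be the restriction of $\mathbb G_N$ to the ball of radius $R$. Then $\psi(\pi_R,0,\sigma)\uparrow N\Psi(\sigma)$ as $R\to\infty$.

*Proof.* (a) The term $d_U$ comes from (G). Fix $x$ and let $\delta=\sigma'_x-\sigma_x$. The field $z_x$ and its counterterm together contribute
$$\tfrac12\mathbb E\big\langle\delta_k|u(x)|^2-\delta_{\alpha\wedge\alpha'}\,u(x)\cdot u'(x)-(\delta_k-\bar\delta)|u(x)|^2\big\rangle_t .$$
Include $U$ in the root mark. The Gibbs mean of $|u(x)|^2$ given $\alpha$ is then a function of the marks along $\alpha$. By (C2),
$$\bar\delta\,\mathbb E\langle|u(x)|^2\rangle_t=\mathbb E\langle\delta_{\alpha\wedge\alpha'}|u(x)|^2\rangle_t.$$
By symmetry between the replicas, the contribution equals $\frac14\mathbb E\langle\delta_{\alpha\wedge\alpha'}|u(x)-u'(x)|^2\rangle_t$.

(b) By (C1) and monotone convergence, it suffices to run the recursion with $\pi=\mathbb G_N$. This factorises over coordinates, so take $N=1$. Let $B_j=A+[\sigma](v_j)$ and $l_j=\log\det(A^{-1}B_j)$. Then
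$$B_0=A,\qquad B_j-v_j(\sigma_j-\sigma_{j-1})=B_{j-1}\succ0,\qquad B_k=A+\sigma_k-\bar\sigma .$$
Thus $X_k=\frac12z^{\mathsf T}B_k^{-1}z-\frac12l_k$. For $g\sim N(0,\sigma_j-\sigma_{j-1})$,
$$\frac1{v_j}\log\mathbb E\exp\Big(\frac{v_j}2(z+g)^{\mathsf T}B_j^{-1}(z+g)\Big)=\frac12z^{\mathsf T}B_{j-1}^{-1}z+\frac{l_j-l_{j-1}}{2v_j}.$$
Summation by parts gives
$$\mathbb EX_0=\tfrac12\operatorname{Tr}(A^{-1}\sigma_0)+\tfrac12\sum_{j=1}^kl_j\big(v_j^{-1}-v_{j+1}^{-1}\big)=\Psi(\sigma).\qquad∎$$

**Proposition 7.** Let $E$ be a Borel set of positive measure, $U$ a continuous centred Gaussian field, $\sigma$ a path, and $b\ge0$ measurable. Suppose that
$$d_U(u,u')\le2N\big(b(v)+\sigma(v)\cdot\rho\big)\quad\text{for all }u,u'\in E,\ v\in[0,1).$$
Then $\frac1N\mathbb E\log\int_Ee^Ud\mathbb G_N\le\Psi(\sigma)+\frac12\int_0^1b$.

*Proof.* Approximating $\sigma$ from above preserves the hypothesis, so by continuity of $\Psi$ we may assume that $\sigma$ is a step path. Apply Lemma 6(a) with $\sigma'=0$ and $\pi=\pi_R|_E$. By (C2) the derivative is at most
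$$\frac N2\sum_j(v_{j+1}-v_j)\inf_{[v_j,v_{j+1})}b\ \le\ \frac N2\int_0^1b.$$
By Lemma 6(b), the value at $t=0$ is at most $N\Psi(\sigma)$. Let $R\to\infty$. ∎

Taking $U=-\sum_xV_x(u(x))$ and $b=\sum_x\hat f_x(\sigma_x)$ gives $P_N\le P$.

## 4. The lower bound

Let $\beta=1$. We use Panchenko's ultrametricity and synchronisation theorems in the following form ([P1, §2.4] and [P2, Theorem 4]).

**(S)** Let $(q^{ij})_{i,j\ge1}$ be a symmetric, weakly exchangeable random array with entries in $[0,1]^\Omega$. Assume that each coordinate array is positive semidefinite with unit diagonal. Assume also the Ghirlanda–Guerra identities: given $(q^{ij})_{i,j\le\ell}$, the law of $q^{1,\ell+1}$ is $\ell^{-1}(\operatorname{Law}(q^{12})+\sum_{j=2}^\ell\delta_{q^{1j}})$, for every $\ell$. Then $(q^{ij})_{i\ne j}$ has the law of $(\mathsf q(v^{ij}))_{i\ne j}$ for a coordinatewise nondecreasing function $\mathsf q$.

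Here $(v^{ij})$ is the overlap array of the continuous Ruelle cascade. Its entries are uniform on $[0,1]$. For any finite partition, the indices of the cells containing the $v^{ij}$ have the joint law of $(\alpha^i\wedge\alpha^j)$, with the $\alpha^i$ sampled from $(w_\alpha)$.

### Step 0: reduction to finite sums

Choose a function $\lambda\mapsto\lambda^-\in[0,\lambda]$ that takes finitely many values, vanishes near 0, and makes each $\epsilon_x=\int(\lambda-\lambda^-)\,d\nu_x$ small. Let $g_x(r)=\int(1-e^{-\lambda^-r})\,d\nu_x$. Then
$$g_x(r)\le f_x(r)\le g_x(r)+\epsilon_xr,\qquad g_x'(0)+\epsilon_x=S_x.$$
Hence $P_N^f\ge P_N^g$ and $\hat f_x(s+\epsilon_x)\le\hat g_x(s)$. Since $[\sigma+\epsilon]=[\sigma]$, we get $P^f\le P^g+\frac12\operatorname{Tr}(A^{-1}\epsilon)$. We may therefore assume that every $\nu_x$ has finite support.

### Step 1: perturbation and telescoping

Write
$$\sum_xf_x(\rho_x)=\sum_{p\ge1}c_p^2(1-\Gamma_p),\qquad\Gamma_p=e^{-\lambda_p\cdot\rho}.$$
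Here the list $\lambda_p\in[0,\infty)^\Omega$ contains every nonzero vector with nonnegative integer entries. Only finitely many $c_p\ge0$ are nonzero, and for those $p$ the vector $\lambda_p$ is supported on one site.

We separate the dimension $N$ from a real scale parameter $M\ge1$. In this section, $\rho_x=|u(x)-u'(x)|^2/2M$. Let $U_p$ be independent centred Gaussian fields with covariance $M\Gamma_p$. Let $\xi_p$ be independent and uniform on $[1,2]$, and put
$$a_p=c_p+M^{-1/10}\frac{2^{-p}\xi_p}{1+|\lambda_p|},\qquad\Phi(N,M)=\mathbb E\log\int e^{\sum_pa_pU_p}d\mathbb G_N .$$
The expectation $\mathbb E$ does not integrate $\xi$. Let $s_x^{ij}=f_x'(\rho_x(u^i,u^j))$.

Since $f(r)-rf'(r)=\hat f(f'(r))$, (G) gives
$$\Phi(N,N)=NP_N+O(N^{9/10}),\qquad\partial_M\Phi=\tfrac12\sum_x\mathbb E\langle\hat f_x(s_x^{12})\rangle+O(M^{-1/10}). \tag{6}$$
The functions $\hat f_x$ are now bounded and continuous on $[0,S_x]$, so $\partial_M\Phi$ is bounded. Define
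$$I(N,M)=\Phi(N+1,M)-\Phi(N,M)+\partial_M\Phi(N,M).$$
Jensen's inequality in the last coordinate gives $\Phi(N+1,M)\ge\Phi(N,M)$. Hence $I$ is bounded below. We will prove that
$$\liminf_N\mathbb E_\xi I(N,M_N)\ge P\quad\text{whenever }M_N=N+O(1). \tag{7}$$

This suffices. Fix $b\ge1$ and let $\Xi(N)=b^{-1}\int_N^{N+b}\mathbb E_\xi\Phi(N,M)\,dM$. Because $\partial_M\Phi$ is bounded,
$$\Xi(N+1)-\Xi(N)=\frac1b\int_{N+1}^{N+1+b}\mathbb E_\xi I(N,M)\,dM+O(1/b).$$
Summing over $N$ and using (6) and (7) gives $\liminf P_N\ge P-O(1/b)$. Now let $b\to\infty$.

### Step 2: the limiting array

Regard the logarithm of the partition function as a convex function $\phi$ of $a_p$. Then
$$\mathbb E\phi'=\mathbb E\langle U_p\rangle=a_pM\,\mathbb E\langle1-\Gamma_p\rangle=O(M),\qquad\mathbb E|\phi-\mathbb E\phi|=O(M^{1/2}).$$
The parameter $a_p$ is uniform on an interval of length of order $M^{-1/10}$. So the thermal variance $\phi''$ of $U_p$ has mean $O_p(M^{11/10})$. Convexity gives, for $0<h\le1$,
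$$\mathbb E|\phi'(a)-\mathbb E\phi'(a)|\le\mathbb E\phi'(a+h)-\mathbb E\phi'(a-h)+O(M^{1/2}/h).$$
The average of the right side over $a=a_p$ is $O_p(hM^{11/10}+M^{1/2}/h)$. Taking $h=M^{-3/10}$,
$$\mathbb E_\xi\mathbb E\big\langle|U_p-\mathbb E\langle U_p\rangle|\big\rangle=O_p(M^{4/5}).$$

Suppose (7) fails. Since $I$ is bounded below, there is $\eta>0$ such that, along a subsequence, the event $\{I\le P-\eta\}$ has $\xi$-probability bounded away from zero. We can thus choose deterministic $\xi=\xi^{(N)}$ in this event such that
$$\mathbb E\big\langle|U_p-\mathbb E\langle U_p\rangle|\big\rangle=o(M^{9/10})=o(a_pM)\quad\text{for every }p. \tag{8}$$
Pass to a further subsequence along which the array $q_x^{ij}=e^{-\rho_x(u^i,u^j)}$ converges in law. For a bounded function $F$ of $\ell$ replicas, integration by parts gives
$$\mathbb E\langle F\,U_p(u^1)\rangle=a_pM\,\mathbb E\Big\langle F\Big(\sum_{j\le\ell}\Gamma_p^{1j}-\ell\,\Gamma_p^{1,\ell+1}\Big)\Big\rangle .$$
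The $\Gamma_p$ include all nonconstant monomials in $(q_x)$. Together with (8), this shows that the limit satisfies the Ghirlanda–Guerra identities.

The map $q\mapsto f_x'(-\log q)$ is continuous and increasing on $[0,1]$. So by (S) there is a path $\sigma$ with $(s^{ij})_{i\ne j}\Rightarrow(\sigma(v^{ij}))_{i\ne j}$. In particular,
$$\partial_M\Phi\to\tfrac12\sum_x\int_0^1\hat f_x(\sigma_x),\qquad\kappa:=S-\mathbb E\langle s^{12}\rangle\to S-\bar\sigma. \tag{9}$$

### Step 3: adding one coordinate

Write a configuration in dimension $N+1$ as $(u,\varepsilon)$, with $\varepsilon\in\mathbb R^\Omega$, and put $\varepsilon^2=(\varepsilon_x^2)_x$. Expanding $\exp(\sum_x\lambda_{px}\varepsilon_x\varepsilon'_x/M)$ in the covariance shows that we may realise
$$U_p(u,\varepsilon)=e^{-\lambda_p\cdot\varepsilon^2/2M}\Big(U_p(u)+\sum_x\sqrt{\lambda_{px}/M}\;\varepsilon_xU_{px}(u)\Big)+\widetilde U_p(u,\varepsilon).$$
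Here the $U_{px}$ are independent copies of $U_p$, and $\widetilde U_p$ is an independent centred Gaussian field. For a lower bound on $\Phi(N+1,M)$ we restrict to $|\varepsilon|\le R$ and, by Jensen's inequality, drop the $\widetilde U_p$.

The fields $z_x=\sum_pc_p\sqrt{\lambda_{px}/M}\,U_{px}$ are independent, with covariance $f_x'(\rho_x)$. The remaining exponent is $\sum_pa_pU_p(u)+X+Y$, where $X=z(u)\cdot\varepsilon-\frac12\kappa\cdot\varepsilon^2$ and
$$Y=\tfrac12\kappa\cdot\varepsilon^2+\sum_pa_p\big(e^{-\lambda_p\cdot\varepsilon^2/2M}-1\big)U_p(u)+Y'.$$
The term $Y'$ is linear in the $U_{px}$ and has variance $o(1)$, uniformly in $u$ and $|\varepsilon|\le R$.

Two integrations by parts give $\mathbb E\langle U_p^2\rangle\le CM^2$ uniformly in $p$. So the terms of the sum with $c_p=0$ contribute $O_R(M^{-1/10})$ in mean absolute value. In the finitely many other terms, (8) lets us replace $U_p$ by $a_pM\,\mathbb E\langle1-\Gamma_p\rangle$. These terms then cancel $\frac12\kappa\cdot\varepsilon^2$ up to $o(1)$, because $\kappa_x=\sum_pc_p^2\lambda_{px}\mathbb E\langle1-\Gamma_p\rangle$.

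Let $\mathbb E'$ integrate the $U_{px}$. Let $\langle\cdot\rangle'$ be the product of the Gibbs measure in $u$ and the normalised restriction of $\mathbb G_1$ to $|\varepsilon|\le R$. We have shown that $\mathbb E\langle(\mathbb E'Y^2)^{1/2}\rangle'\to0$. Jensen's inequality, used twice, gives
$$\log\langle e^{X+Y}\rangle'\ge\log\langle e^X\rangle'-\big\langle|Y|\,e^{X-\langle X\rangle'}\big\rangle'.$$
Since $\mathbb E'e^{2(X-\langle X\rangle')}\le C_R$, the last term has mean $o(1)$ by Cauchy–Schwarz. Therefore
$$\Phi(N+1,M)-\Phi(N,M)\ge\mathbb E\log\langle\chi(z(u),\kappa)\rangle-o(1), \tag{10}$$
where
$$\chi(z,\kappa)=\int_{|\varepsilon|\le R}e^{z\cdot\varepsilon-\kappa\cdot\varepsilon^2/2}\,\mathbb G_1(d\varepsilon).$$

### Step 4: passage to the limit

Let $\sigma^{(k)}$ be step paths increasing a.e. to $\sigma$. We claim that, with $\pi_R$ the restriction of $\mathbb G_1$,
$$\lim_N\mathbb E\log\langle\chi(z(u),\kappa)\rangle=\lim_k\psi(\pi_R,0,\sigma^{(k)}). \tag{11}$$

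Let $g$ be an independent centred Gaussian vector whose covariance is $S$ minus the last value of $\sigma^{(k)}$. Then
$$\psi(\pi_R,0,\sigma^{(k)})=\mathbb E\log\sum_\alpha w_\alpha\,\mathbb E_g\chi\big(z(\alpha)+g,\ S-\bar\sigma^{(k)}\big).$$
On each side of (11), replace the average inside the logarithm by the empirical mean over $\ell$ independent samples, $u^i$ or $(\alpha^i,g^i)$. The error is $O_R(\ell^{-1/2})$, uniformly in $N$ and $k$. This follows from Cauchy–Schwarz, the bound $|\log\chi|\le C_R(1+|z|)$, and $|\log a-\log b|\le|a-b|(a^{-1}+b^{-1})$.

After the Gaussian fields are integrated out, the two empirical expressions are expectations of the same bounded continuous function. Its arguments are the second argument of $\chi$ and an $\ell\times\ell$ covariance array with diagonal $S$. The off-diagonal entries are $s^{ij}$ on the left and $\sigma^{(k)}(v^{ij})$ on the right. Both arrays converge in law to $(\sigma(v^{ij}))$, and both second arguments converge to $S-\bar\sigma$. This proves (11).

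By the monotonicity in Lemma 6(a), the limit in (11) is at least $\psi(\pi_R,0,\sigma^{(k)})$ for each $k$. Let $R\to\infty$ using Lemma 6(b), and then $k\to\infty$. With (9) and (10) this yields $\liminf I\ge\mathcal M(\sigma)\ge P$, contradicting $I\le P-\eta$. So (7) holds, and Theorem 1 is proved for $\beta<\infty$.

### Zero temperature

Extend a minimiser of $\mathcal M_\beta$ by the value $S$ on $[\beta,\infty)$. There $\hat f_x(\sigma_x)=0$, and $[\sigma]$ is constant and at most $\beta S$. Hence
$$P_\beta\le P_\infty\le P_\beta+\frac1{2\beta}\log\det(I+\beta A^{-1}S). \tag{12}$$

For fixed $N$, Laplace's method and Fatou's lemma give $P_{N,\infty}\le\liminf_{\beta\to\infty}P_{N,\beta}\le P_\infty$. Fatou's lemma applies because Jensen's inequality bounds the random free energy below by a centred Gaussian variable of bounded variance.

Conversely, $H_{(1+\eta)A}\ge\min H_A+H^0_{\eta A}$ for $\eta>0$. So
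$$P_{N,\beta}((1+\eta)A)\le P_{N,\infty}(A)+\frac{|\Omega|}{2\beta}\log\frac{1+\eta}\eta .$$
Let $N\to\infty$, then $\beta\to\infty$, then $\eta\to0$, using (12) and (5). This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

**(a)** For a symmetric matrix $C$ and small $s$, let
$$\phi_N(s)=\frac1{\beta N}\log\int e^{-\beta H_{A+sC}}du,$$
read as $-\frac1N\min H_{A+sC}$ if $\beta=\infty$. This function is convex, and $-\frac12\langle\operatorname{Tr}C\widehat Q\rangle$ is a subgradient at 0. By Theorem 1,
$$\mathbb E\phi_N(s)\le\phi(s):=\mathcal M_\beta^{A+sC}(\sigma)-\frac1{2\beta}\log\det\frac{\beta(A+sC)}{2\pi},$$
and $\mathbb E\phi_N(0)\to\phi(0)$. By (5), $\phi'(0)=-\frac12\operatorname{Tr}CQ$. Thus (T) gives $\mathbb E\langle\widehat Q\rangle\to Q$.

The Gaussian Poincaré inequality now gives
$$\operatorname{Var}\phi_N(0)\le N^{-2}\sum_xS_x\,\mathbb E\langle|u(x)|^2\rangle=O(1/N).$$
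Since $A$ was arbitrary, the same holds for $\phi_N(s)$. By Markov's inequality, with Gibbs probability tending to 1,
$$-\tfrac s2\operatorname{Tr}C\widehat Q\le\phi_N(s)-\phi_N(0)+N^{-1/2}.$$
For $\beta=\infty$ this holds surely. The right side is at most $\phi(s)-\phi(0)+o_{\mathbb P}(1)$. Taking small $s$ of both signs shows that $\widehat Q\to Q$ in probability.

The diagonal entries of $\widehat Q$ are nonnegative and their means converge, so they converge in $L^1$. They dominate the other entries, which therefore also converge in $L^1$.

**(b)** Take $\beta=1$ and $U=-\sum_xV_x(u(x))$. Choose $\delta_N\to0$, with $\delta_N\ge1/N$, so slowly that
$$E_N=\{u:|\widehat Q_{xx}-Q_{xx}|\le\delta_N\text{ for all }x\}$$
has expected Gibbs probability tending to 1. Then $\frac1N\log\int_{E_N}e^Ud\mathbb G_N\to P$ in probability. Since $\mathbb G_N(E_N)\ge e^{-O(N)}$, Jensen's inequality bounds the negative part of this variable in $L^2$. Fatou's lemma and the bound $P_N\le P$ show that its mean also tends to $P$.

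Fix a site $x$, and write $f=f_x$ and $q=Q_{xx}>0$. For $\tau\in(0,1)$ consider
$$U_\epsilon(u)=U(u)-\epsilon V_x(\tau u(x)),\qquad\varphi_N(\epsilon)=\frac1N\mathbb E\log\int_{E_N}e^{U_\epsilon}d\mathbb G_N .$$
The function $\varphi_N$ is convex. For $u,u'\in E_N$ and large $N$, we have $\rho_x\le3q$ and
$$|u(x)-\tau u'(x)|^2/2N=\tau\rho_x+c_\tau+O(\delta_N),\qquad c_\tau=(1-\tau)^2q/2 .$$
Put $g(r)=f(\tau r+c_\tau)-f(c_\tau)$. Computing covariances of increments gives, for $|\epsilon|\le1$,
$$\frac{d_{U_\epsilon}(u,u')}{2N}=\sum_{x'}f_{x'}(\rho_{x'})+2\epsilon\big(g(\rho_x)+O(\delta_N)\big)+\epsilon^2f(\tau^2\rho_x).$$
By (G), $\varphi_N'(0)=\mathbb E\langle g(\rho_x)\rangle_{E_N}+O(\delta_N)$, where the Gibbs measure is conditioned on $E_N$. By Proposition 7, $\limsup\varphi_N\le\varphi$, where
$$\varphi(\epsilon)=P+\frac12\int_0^1\Big\{\max_{0\le r\le3q}\big(f(r)+2\epsilon g(r)-\sigma_x(v)r\big)-\hat f(\sigma_x(v))\Big\}dv+\epsilon^2f(3q).$$

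At $\epsilon=0$ the integrand is nonpositive, while $\varphi_N(0)\to P$. So the integrand vanishes a.e. By strict concavity of $f$, for a.e. $v$ the unique maximiser is $r_x(\sigma_x(v))\le3q$. The envelope theorem and dominated convergence give $\varphi'(0)=\int_0^1g(r_x(\sigma_x(v)))\,dv$.

By (T), every subsequential limit $\pi$ of the law of $\rho_x$, which is supported in $[0,3q]$, satisfies
$$\int f(\tau r+c_\tau)\,\pi(dr)=\int_0^1f\big(\tau r_x(\sigma_x(v))+c_\tau\big)\,dv\qquad(0<\tau<1).$$
For $j\ge1$, the $j$-th derivative of $f(\tau r+c_\tau)$ at $\tau=0$ is a polynomial in $r$ of degree $j$. Its leading coefficient is $f^{(j)}(q/2)\ne0$. So the two compactly supported laws have the same moments, and they coincide.

This holds for every minimiser. The map $r_x$ is injective on $[0,S_x]$, and a right-continuous nondecreasing function is determined by its law. Hence the minimiser is unique. ∎

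## 6. Proof of Theorem 3

For $a>0$ let $\eta_a(\kappa)=\sup_{p\le a}(p\kappa-p^2/2)$. This equals $\kappa^2/2$ for $\kappa\le a$, and $a\kappa-a^2/2$ for $\kappa\ge a$.

**Lemma 8.** For every bounded, nondecreasing, right-continuous $s:[0,1)\to\mathbb R$,
$$\int_0^1\eta_a([s](v))\frac{dv}{v^2}\le\int_0^1\eta_a(s(v))\,dv .$$

*Proof.* Let $k(b)=\int_0^1(b-s)_+$, so that $[s](v)=k(s(v))$. Choose $b>s(0)$ with $k(b)=a$, and put $\tilde s=\min(s,b)$. Then $[\tilde s]=\min([s],a)$. Therefore
$$\eta_a([s])=\tfrac12[\tilde s]^2+a[s-\tilde s].$$
The function $p=\tilde s-\int_0^1\tilde s$ has mean zero. Since $b-\int_0^1\tilde s=a$, we have $p\le a$, with equality where $s>\tilde s$. By (3), the left side of the lemma equals
$$\tfrac12\int p^2+a\int(s-\tilde s)=\int\big(ps-\tfrac12p^2\big)\le\int\eta_a(s).\qquad∎$$

Take $\beta=1$. The unique minimiser among constant paths is $\sigma^0$. Put
$$h_x(\kappa)=\hat f_x(\sigma_x^0+\kappa)-\hat f_x(\sigma_x^0)+(A^{-1})_{xx}\,\kappa .$$
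Condition (1) says that $J(\kappa)\le\sum_xh_x(\kappa_x)$ for all $\kappa\ge0$. It suffices to check (1) on the box $0\le\kappa\le S-\sigma^0$, because $\hat f_x$ is constant beyond $S_x$ and the left side of (1) is increasing in $\kappa$.

*Necessity.* For $\kappa$ in the box, let $\sigma=\sigma^0+\kappa1_{[v,1)}$. Then
$$\frac{2(\mathcal M(\sigma)-\mathcal M(\sigma^0))}{1-v}=\frac1v\log\det(I+vA^{-1}\kappa)+\sum_x\big(\hat f_x(\sigma^0_x+\kappa_x)-\hat f_x(\sigma_x^0)\big).$$
If the model is RS this is nonnegative. Letting $v\uparrow1$ gives (1).

*Sufficiency.* Since $f_x'$ is convex and decreasing, $r_x$ is convex. So $h_x'$ is concave, nondecreasing and eventually constant, and $h_x(0)=h_x'(0)=0$.

Let $\pi_x=-dh_x''$ on $(0,\infty)$. This is a positive measure of total mass $h_x''(0)$, and $h_x=\int\eta_a\,\pi_x(da)$ on $[0,\infty)$. For $-\sigma_x^0\le\kappa<0$, concavity of $h_x'$ gives
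$$h_x(\kappa)\ge\tfrac12h_x''(0)\kappa^2=\int\eta_a(\kappa)\,\pi_x(da).$$
Let $\sigma$ be any path. Use (1), and then Lemma 8 with $s=\sigma_x-\sigma_x^0$, for which $[s]=[\sigma_x]$:
$$\int_0^1J([\sigma])\frac{dv}{v^2}\le\sum_x\int_0^1h_x([\sigma_x])\frac{dv}{v^2}\le\sum_x\int_0^1h_x(\sigma_x-\sigma_x^0)\,dv .$$
By (4), the last expression minus the first is $2(\mathcal M(\sigma)-\mathcal M(\sigma^0))$. So $\sigma^0$ is the minimiser.

*The spectral statements.* The scaling to $\beta=1$ preserves $W_\beta T$ and $\Lambda_\infty$. Let $\kappa\ge0$ be a Perron eigenvector of $W_1T$. As $\epsilon\downarrow0$,
$$\sum_xh_x(\epsilon\kappa_x)-J(\epsilon\kappa)=\tfrac12\epsilon^2(1-\Lambda_1)\,\kappa^{\mathsf T}W_1^{-1}\kappa+o(\epsilon^2).$$
So (1) fails when $\Lambda_\beta>1$. If $\Lambda_\infty>1$, this happens for all large $\beta$.

If $\Lambda_\infty\le1$, then $W_\infty=\operatorname{diag}|f_x''(0)|$ is finite and $T\preceq W_\infty^{-1}$. On the box we have $h_x''\ge1/|f_x''(0)|$. Therefore
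$$J(\kappa)\le\tfrac12\kappa^{\mathsf T}W_\infty^{-1}\kappa\le\sum_xh_x(\kappa_x),$$
and (1) holds. ∎

## 7. Proof of Theorem 4

Write $A_L=\mu-\Delta$, $p_{N,L}=L^{-d}P_{N,\beta}$ and $p_L=L^{-d}P_\beta$.

**Reduction to scalar paths.** For $\beta<\infty$, uniqueness and translation invariance make the minimiser independent of the site. By the construction in (12), such paths also suffice for $\beta=\infty$.

Let $\mathcal M^a$ be the one-site functional with $A=a$. Then $p_L$ is the minimum over scalar paths of the average of $\mathcal M^{\mu+e(p)}(\sigma)$ over the Fourier modes of the torus. By (5), $a\mapsto\mathcal M^a(\sigma)$ is Lipschitz on $[\mu,\infty)$, uniformly over paths of finite cost. So these averages converge uniformly to $\int\mathcal M^{\mu+e(p)}(\sigma)\,dp$. Hence $p_L$ converges to the minimum $p_\infty$ of this integral, which is attained as in Section 2.

**A convex form.** Put $k(s)=\int_0^\beta(s-\sigma(y))_+dy$, so that $k'(s+)=|\{y:\sigma(y)\le s\}|$. We claim that
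$$2\mathcal M^a(\sigma)=\int_0^S\Big\{\frac1{a+k(s)}+k(s)\,\omega(s)\Big\}ds-\frac1\beta\log\Big(1+\frac{k(S)}a\Big). \tag{13}$$
Taylor's formula at $S$ gives $\hat f(b)=\int_0^S(s-b)_+\omega(s)\,ds$. So $\int_0^\beta\hat f(\sigma)=\int_0^Sk\omega$.

For the remaining terms, first take $\beta<\infty$ and a step path with values $\sigma_0,\dots,\sigma_n$ and jumps at $y_1,\dots,y_n$. Then $k$ has slope 0 on $[0,\sigma_0]$, slope $y_j$ on $[\sigma_{j-1},\sigma_j]$, and slope $\beta$ on $[\sigma_n,S]$. Also $k(\sigma_j)=[\sigma](y_j)$. With $l_j=\log(1+k(\sigma_j)/a)$,
$$\int_0^S\frac{ds}{a+k(s)}-\frac1\beta\log\Big(1+\frac{k(S)}a\Big)=\frac{\sigma_0}a+\sum_{j=1}^n\frac{l_j-l_{j-1}}{y_j}-\frac{l_n}\beta=2\Psi(\sigma).$$
General paths follow by approximation. The case $\beta=\infty$ follows by letting $\beta\to\infty$, since $k(S)\le\beta S$. This proves (13).

The map $\sigma\mapsto K=\mu+k$ is a bijection from paths of finite cost onto $\{K\in\mathcal K:\mathcal E(K)<\infty\}$. By (13), it turns the limiting functional into $\mathcal E$. Since $R_1$ is strictly convex and decreasing, $\mathcal E$ is strictly convex. So its minimiser is unique.

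For $\beta<\infty$, compactness and lower semicontinuity now show that the torus minimisers converge a.e. to the corresponding path. With Theorem 2(b), this proves the assertion about the law of $f'(\rho_0)$.

**Uniformity in $L$.** We already know that $p_{N,L}\le p_L$. Fix $\ell\ge3$. Pack $\lfloor L/\ell\rfloor^d$ boxes of side $\ell$ into the torus, and treat the leftover sites as singletons. On each edge that is not internal to a box, use $|a-b|^2\le2|a|^2+2|b|^2$.

This gives a block diagonal matrix $A'\succeq A_L$, with the same block $A^\square_\ell$ on every box, and
$$\operatorname{Tr}(A'-A_L)\le CL^d(1/\ell+\ell/L).$$
Since $H_{A_L}\le H_{A'}$,
$$P_{N,\beta}(A_L)\ge P_{N,\beta}(A')-\frac1{2\beta}\log\det(A_L^{-1}A')\ge P_{N,\beta}(A')-\frac{\operatorname{Tr}(A'-A_L)}{2\beta\mu}.$$
The quantity $P_{N,\beta}(A')$ is a sum over blocks. Each block contributes at least 0, by Jensen's inequality or by taking $u=0$. It contributes at most $S/2\mu$ per site, by Theorem 1 with $\sigma\equiv S$. Thus
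$$p_{N,L}\ge\ell^{-d}P_{N,\beta}(A_\ell^\square)-C(1/\ell+\ell/L).$$
The matrix $A^\square_\ell-A_\ell$ is positive semidefinite with trace $O(\ell^{d-1})$. Theorem 1, applied to the nontransitive matrix $A_\ell^\square$, together with (5) gives
$$\lim_N\ell^{-d}P_{N,\beta}(A_\ell^\square)\ge p_\ell-C/\ell.$$
Letting $\ell\to\infty$ shows that $p_{N,L}\to p_\infty$ as $\min(N,L)\to\infty$. Combined with convergence for each fixed $L$, this gives uniformity in $L$.

**The two-point function.** Let $C_z$ be the average of the shift matrices by $z$ and $-z$. The eigenvalues of $A_L+sC_z$ are $\mu+e(p)+s\cos(p\cdot z)$. Repeat the first paragraph of the proof of Theorem 2(a), divided by $L^d$, along any sequence with $\min(N,L)\to\infty$.

The required upper bound comes from Theorem 1, which holds for every $N$ and $L$, with the path corresponding to $K$ as trial path. The limit at $s=0$ has just been established. Now (T), translation invariance and differentiation of (13) in $a$ give (2). ∎

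## 8. Proof of Theorem 5

### Step 1: $m$ is strictly convex near 0

The function $m$ is increasing, and $m(0+)=0$. Since $e(p)\sim|p|^2$, rescaling $p$ gives the following as $m\downarrow0$:

- $R_2(m)\sim c\,m^{d/2-2}$ for $d\le3$, and $R_2(m)\asymp\log(1/m)$ for $d=4$;
- $-mR_j'/R_j=jmR_{j+1}/R_j\to j-d/2$ for $j=2,3$ and $d\le4$.

Let $w=-f''$. Differentiating $R_2(m(s))=1/w(r(s))$ and using $r'=-1/w$ gives
$$m'(s)=\frac{R_2(m(s))^2}{2R_3(m(s))}\cdot\frac{-w'(r(s))}{w(r(s))}. \tag{14}$$
The derivative of $\log(R_2^2/R_3)$ with respect to $\log m$ tends to $d/2-1$.

In case (i) this limit is positive. The second factor in (14) is positive and nondecreasing in $s$, because the Laplace transform $w$ is log-convex.

In case (ii) the second factor is a constant times $R_2(m)^{-1/(1+\gamma)}$. The corresponding limit for the whole product is then $d/2-1+\zeta>0$.

In both cases, $m'$ is strictly increasing on some interval $(0,s_1]$, and $m'(0+)=0$.

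### Step 2: comparison

The integrand of $\mathcal E$ is convex in $K(s)$. Over $[\mu,\infty)$ it is minimised at $K^0(s)=\max(\mu,m(s))$. The boundary term is nonincreasing in $K(S)$. Uniqueness of the minimiser $K$ therefore gives:

> If $\widetilde K\in\mathcal K$ lies pointwise between $K$ and $K^0$, and $\widetilde K(S)\ge K(S)$, then $\widetilde K=K$.

Choose $s_0<s_1$ with $m'(s_0)\le\beta$ and $m(s_0)+Sm'(s_0)\le m(s_1)$. Assume $\mu\le m(s_0)/2$. Let $\tilde m$ equal $m$ on $[0,s_0]$ and follow the tangent at $s_0$ afterwards.

Then $g=\max(\mu,\tilde m)$ belongs to $\mathcal K$, and $g\le K^0$ with equality on $[0,s_0]$. Comparison with $\max(K,g)$ shows that $K\ge g$.

Let $\ell$ be a supporting line of $K$ at $s_0$. Replacing $K$ by $\max(g,\ell)$ on $[0,s_0]$ gives another element of $\mathcal K$ lying between $K$ and $K^0$. Hence
$$K=\max(g,\ell)\quad\text{on }[0,s_0]. \tag{15}$$
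Since $\ell(0)\le\mu$ and $\ell(s_0)\ge m(s_0)$, the slope of $\ell$ is at least $c_0=m(s_0)/2s_0$.

### Step 3: the linear piece stays away from 0

For $\eta>0$ let $K_\eta=\max(K-\eta,g)\in\mathcal K$. Minimality of $K$ and convexity of $R_1$ give
$$0\le2\mathcal E(K_\eta)-2\mathcal E(K)\le\int_0^S(K-K_\eta)\big(R_2(K_\eta)-\omega\big)ds+\frac\eta\beta R_1(m(s_0)).$$
On $[s_0,S)$ the integrand is at most $\eta R_2(m(s_0))$. On $(0,s_0]$ it is nonpositive, since $K_\eta\ge m$ there. Divide by $\eta$ and apply Fatou's lemma as $\eta\downarrow0$. This gives
$$\int_{\{s\le s_0:\,K(s)>g(s)\}}\big(\omega-R_2(K)\big)ds\le C, \tag{16}$$
with a nonnegative integrand and with $C$ independent of $\mu$.

Suppose that $K(s_*)>g(s_*)$ for some $s_*<s_0/2$. The function $\ell-g$ is concave, positive at $s_*$ by (15), and nonnegative at $s_0$. So $K=\ell>g$ on $[s_*,s_0)$. In particular, $K(s)\ge c_0s/2$ on $[2s_*,s_0)$. By (16),
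$$\int_{2s_*}^{s_0}\big(\omega(s)-R_2(c_0s/2)\big)_+ds\le C. \tag{17}$$

The integrand in (17) does not depend on $\mu$, and it is not integrable at 0. Indeed, $\int_s^S\omega=r(s)\to\infty$ as $s\downarrow0$. For $d=3,4$, the function $R_2$ is integrable at 0. For $d\le2$, we have $R_2(c_0s/2)=o(R_2(m(s)))=o(\omega(s))$, because $m(s)=o(s)$.

Thus (17) bounds $s_*$ below, independently of $\mu$. So there is $s_2>0$ such that $K=g=\max(\mu,m)$ on $(0,s_2)$ for all $\mu\le m(s_0)/2$.

### Step 4: consequences

Let $\beta<\infty$ and $\mu<m(s_2)$. On $(m^{-1}(\mu),s_2)$, the distribution function $K'/\beta=m'/\beta$ is continuous and strictly increasing. By Theorem 4, the support of the limiting law of $\rho_0$ contains $[r(s_2),r_\mu]$, where $r_\mu=r(m^{-1}(\mu))\to\infty$ as $\mu\downarrow0$.

For any $\beta\le\infty$, (2) gives
$$\mathcal D_\mu(z)=2\int(1-\cos(p\cdot z))\Big\{\int_0^S\frac{ds}{(e(p)+K(s))^2}+\frac1{\beta(e(p)+K(S))}\Big\}dp .$$
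For $s\ge s_2$, both $K(s)$ and $m(s)$ are at least $m(s_2)$. So this range of $s$ contributes $O(1)$ to both $\mathcal D_\mu$ and $\mathcal D_*$, uniformly in $z$ and $\mu$. The last term in braces also contributes $O(1)$. As $\mu\downarrow0$, the contribution of $s<s_2$ to $\mathcal D_\mu$ increases to the corresponding part of $\mathcal D_*$. This part is finite for $d\ge3$ because $|p|^{-2}$ is integrable, and in case (ii) by the estimate below. The stated bound on $|\mathcal D_\mu-\mathcal D_*|$ follows.

Finally, in case (ii), $\omega(s)$ is a constant times $s^{-(1+\gamma)/\gamma}$. So $m(s)\sim c_1s^{1/(\gamma\zeta)}$, where $\gamma\zeta=2-d/2-\zeta<1$. Substituting $s=e(p)^{\gamma\zeta}s'$ gives
$$\int_0^S\frac{ds}{(e(p)+m(s))^2}\sim c_2|p|^{-d-2\zeta}\qquad(p\to0),$$
and the left side is at most $C|p|^{-d-2\zeta}$ on $[-\pi,\pi]^d$. Since $0<\zeta<1$, the integral $\int_{\mathbb R^d}(1-\cos p_1)|p|^{-d-2\zeta}d^dp$ is finite and positive. Rescale $p$ by $|z|$ and rotate. Dominated convergence gives $\mathcal D_*(z)\sim c|z|^{2\zeta}$. ∎

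## References

[ASS] M. Aizenman, R. Sims, S. Starr, *Extended variational principle for the Sherrington–Kirkpatrick spin-glass model*, Phys. Rev. B 68 (2003), 214403.

[BBM] G. Ben Arous, P. Bourgade, B. McKenna, *Landscape complexity beyond invariance and the elastic manifold*, arXiv:2105.05051.

[BK1] G. Ben Arous, P. Kivimae, *The free energy of the elastic manifold*, arXiv:2410.19094.

[BK2] G. Ben Arous, P. Kivimae, *The Larkin mass and replica symmetry breaking in the elastic manifold*, arXiv:2410.22601.

[BK3] G. Ben Arous, P. Kivimae, *Wandering exponents and the free energy of the high-dimensional elastic polymer*, arXiv:2605.05631.

[C] H.-B. Chen, *Self-overlap correction simplifies the Parisi formula for vector spins*, arXiv:2303.16284.

[G] F. Guerra, *Broken replica symmetry bounds in the mean field spin glass model*, Comm. Math. Phys. 233 (2003), 1–12.

[K] A. Klimovsky, *High-dimensional Gaussian fields with isotropic increments seen through spin glasses*, arXiv:1108.5300.

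[MP] M. Mézard, G. Parisi, *Replica field theory for random manifolds*, J. Physique I 1 (1991), 809–836; *Manifolds in random media: two extreme cases*, J. Physique I 2 (1992), 2231–2242.

[P1] D. Panchenko, *The Sherrington–Kirkpatrick Model*, Springer, 2013.

[P2] D. Panchenko, *The free energy in a multi-species Sherrington–Kirkpatrick model*, Ann. Probab. 43 (2015), 3494–3513.

[PT] D. Panchenko, M. Talagrand, *Guerra's interpolation using Derrida–Ruelle cascades*, arXiv:0708.3641.

[XZ] H. Xu, Q. Zeng, *Hessian spectrum at the global minimum and topology trivialization of locally isotropic Gaussian random fields*, arXiv:2210.15254.
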